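# Compression of Lie groups and lattices in $L^1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $1<p<\infty$, Tessera determined the possible compression functions of embeddings into $L^p$ of connected Lie groups of exponential growth and of many lattices. We treat the endpoint $p=1$. We classify the connected Lie groups and polycyclic groups that embed quasi-isometrically into $L^1$, answering a question of Tessera. For those that embed quasi-isometrically into a CAT(0) space, we determine all attainable compression functions. Either linear compression is attained, or $f$ is attained exactly when $\int_1^\infty (f(t)/t)^2\,dt/t<\infty$. The second alternative holds for all simple Lie groups of higher rank and for their lattices. This also answers Cornulier's question on embeddings of symmetric spaces into products of trees.

## 1. Introduction

Connected Lie groups carry left-invariant Riemannian metrics, and finitely generated groups carry word metrics. We write $|g|=d(1,g)$ and $B(n)=\{g:|g|\le n\}$. The symbol $L^p$ denotes any space $L^p(\mu)$. Implicit constants in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on the group and on fixed auxiliary choices.

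For a map $F:G\to L^p$, put
$$L(F)=\sup_{g,h}\frac{\|F(g)-F(h)\|}{1+d(g,h)},\qquad \rho_F(t)=\inf_{d(g,h)\ge t}\|F(g)-F(h)\|.$$
Let $\rho_{F,n}(t)$ be the same infimum restricted to $g,h\in B(n)$. An increasing unbounded function $f$ is *$L^p$-attainable* if there are a map $F$ with $L(F)<\infty$ and a constant $C$ such that $f(t)\le C\rho_F(Ct)$ for large $t$. Tessera's condition is
$$\int_1^\infty\Big(\frac{f(t)}t\Big)^q\frac{dt}t<\infty.\tag{$C_q$}$$

### 1.1. Previous results

Tessera [T] considered a class containing connected Lie groups, polycyclic groups and irreducible lattices of higher rank. He showed that $(C_{\max(p,2)})$ implies $L^p$-attainability for every $p\ge1$. He proved the converse for groups of exponential growth when $p>1$. For $p>1$, the converse for nonabelian nilpotent Lie groups was obtained later by Lafforgue–Naor [LN] (the Heisenberg group) and Ryoo [R].

Tessera's converse uses embedded trees, so it says nothing at $p=1$. He asked which connected Lie groups embed quasi-isometrically into $L^1$ [T, §1.5]. The best previous results I know are these.

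* Hyperbolic groups and rank one symmetric spaces embed quasi-isometrically into finite products of trees [BDS], hence into $L^1$.
* The Heisenberg group does not embed [CK1]. Sharp quantitative results for Heisenberg groups are due to Naor–Young [NY1, NY2].
* No nonabelian Carnot group embeds bi-Lipschitzly into $L^1$ [EGLNN]. This excludes every group whose asymptotic cone contains such a Carnot group.
* Higher rank lattices have uniformly Lipschitz actions on $\ell^1$ with compression $t^{1-\varepsilon}$ [GVZ].

By Pauls's theorem [P], the Carnot obstruction never applies to a space that embeds quasi-isometrically into a CAT(0) space. To my knowledge, no restriction on $L^1$-compression beyond the trivial linear bound was known for $\mathrm{SL}_3(\mathbb R)$ or $\mathrm{SL}_3(\mathbb Z)$. Cornulier [C, §1] asked whether $\mathrm{SL}_3(\mathbb R)/\mathrm{SO}_3$, or any irreducible symmetric space of higher rank, embeds quasi-isometrically into a finite product of trees.

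### 1.2. New results

A simply connected solvable Lie group is *triangulable* if its adjoint representation is triangular in some real basis. Every connected Lie group is quasi-isometric to a triangulable group, by an explicit construction [C, §§2, 6]. The same holds for every polycyclic group, since it is virtually a cocompact lattice in a connected Lie group. It therefore suffices to treat triangulable groups.

Let $G$ be triangulable, and let $\mathfrak h$ be a Cartan subalgebra of its Lie algebra. Write the generalized weight decomposition as
$$\mathfrak g=\mathfrak h\oplus\bigoplus_{\alpha\in\Delta}\mathfrak g_\alpha,\qquad \Delta\subset\mathfrak h^*\setminus\{0\}.$$
Let $\mathfrak e$ be the ideal generated by the $\mathfrak g_\alpha$. Then $E=\exp\mathfrak e$ is the exponential radical, and $Q=G/E$ is the largest nilpotent quotient of $G$. Cornulier [C] showed that $G$ embeds quasi-isometrically into a CAT(0) space if and only if $Q$ is abelian.

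Let $\Lambda$ be the set of lines $\mathbb R\alpha$ with $\alpha\in\Delta$. For $\ell\in\Lambda$, let $\mathfrak i_\ell$ be the ideal generated by the $\mathfrak g_\alpha$ with $\alpha\notin\ell$. Define
$$\mathfrak o=\bigcap_{\ell\in\Lambda}\mathfrak i_\ell\qquad(\mathfrak o=0\text{ if }\Delta=\emptyset).$$

**Theorem A.** *A triangulable group $G$ embeds quasi-isometrically into $L^1$ if and only if $Q$ is abelian and $\mathfrak o=0$. More generally, if $\mathfrak o=0$, then $G$ embeds quasi-isometrically into $Q\times L^1$.*

**Theorem B.** *Suppose that $Q$ is abelian and $\mathfrak o\ne0$. There is $C$ such that, for all $F:G\to L^1$ and all $n\ge C$,*
$$\int_1^{\sqrt n}\Big(\frac{\rho_{F,n}(t)}t\Big)^2\frac{dt}t\le C\,L(F)^2.\tag{$*$}$$
*Consequently, $f$ is $L^1$-attainable if and only if it satisfies $(C_2)$.*

For triangulable and polycyclic groups, every $L^1$-attainable function is attained by an orbit map of an affine isometric action (§6.3). So the same characterizations hold for cocycles.

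**Corollary C.** *Let $S$ be a connected semisimple linear Lie group without compact factors, having a simple factor of real rank at least $2$. Let $X$ be $S$, its symmetric space, or an irreducible lattice in $S$.*

1. *The space $X$ satisfies $(*)$, and its $L^1$-attainable functions are exactly those satisfying $(C_2)$.*
2. *If $X$ is a lattice, for example $\mathrm{SL}_3(\mathbb Z)$, the least bi-Lipschitz distortion of $B(n)$ in $L^1$ is $\asymp\sqrt{\log n}$.*

Trees embed isometrically into $L^1$. Together with the known rank one case, this answers Cornulier's question: a symmetric space of noncompact type embeds quasi-isometrically into a finite product of trees if and only if all its irreducible factors have rank one.

**Examples.** If $E$ and $Q$ are abelian, then $G$ embeds. So does $G_1=\mathrm{Heis}_3\rtimes\mathbb R$ with weights $1,-1,0$, and hence so does $G_1\times G_1$. Identifying the two centres in this product gives $\mathrm{Heis}_5\rtimes\mathbb R^2$. For this group $\mathfrak o$ is the centre, so Theorem B applies.

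When $Q$ is nonabelian, Theorem A excludes linear compression, but I do not determine the attainable functions.

### 1.3. Origins of the methods

The use of almost monotone cuts comes from Cheeger–Kleiner [CK2], Lee–Raghavendra [LR] and Cheeger–Kleiner–Naor [CKN]. Lee and Sidiropoulos [LS] applied stability of half-planes to spaces built from branching planes. Here we prove a single-scale stability estimate with exponent $1/2$ and combine it with the commutator structure of $G$.

The embedding in §5 is a randomized version of an idea of Cheeger–Kleiner [CK3], who embedded into $L^1$ the spaces admitting a Lipschitz light map to $\mathbb R$.

## 2. Preliminaries

We use the following known facts for triangulable $G$. Fix a norm on $\mathfrak g$.

**(F1)** For $X\in\mathfrak e$, one has $1+|\exp X|\asymp\log(2+\|X\|)$ [O], [C].

**(F2)** In a simply connected nilpotent group $K$ with its own metric, $\log(2+|\exp X|_K)\asymp\log(2+\|X\|)$, and the volume of balls is doubling [G].

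**(F3)** For each $n\ge1$ there is a probability measure $m_n$ on $B(n)$ such that, for bounded Borel $\varphi$,
$$\Big|\int\varphi(xg)\,dm_n(x)-\int\varphi\,dm_n\Big|\lesssim\frac{1+|g|}n\|\varphi\|_\infty.$$
Indeed, take normalized left Haar measure on one of Tessera's controlled Følner sets [T, §1.2], and push it forward by inversion.

**(F4)** Each asymptotic cone of $Q$ embeds bi-Lipschitzly into the corresponding cone of $G$ [C, §5]. By Pansu's theorem, the cone of $Q$ is a Carnot group with the same nilpotency step as $Q$.

**(F5)** A Banach lattice whose norm is additive on positive elements is an $L^1$-space (Kakutani). In particular, ultraproducts of $L^1$-spaces are $L^1$-spaces. Hilbert space embeds isometrically into $L^1$.

We also use two elementary remarks. First, a map $F$ from $G$ to a Banach space is at distance $O(L(F))$ from an $O(L(F))$-Lipschitz map. To see this, interpolate its values on a net by a Lipschitz partition of unity.

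Second, $\rho_{F,n}(t)\le L(F)(t+2)$ for $1\le t\le n-1$. Hence changing the limits of integration in $(*)$ by bounded factors only changes $C$. It follows that $(*)$ is a quasi-isometry invariant.

## 3. Stability of half-planes

Let $D_R$ be the open disc of radius $R$ about $0$ in $\mathbb R^2$, and write $\|\cdot\|_A$ for the norm of $L^1(A)$. Let $\mathcal H$ consist of the indicators of half-planes and the constants $0,1$.

Put $p_\lambda=(1-\lambda)p+\lambda q$. For a measurable $\{0,1\}$-valued function $u$ on a disc $D$, define
$$N(u)=\int_D\int_D\int_0^1\mathbf 1\{u(p)=u(q)\ne u(p_\lambda)\}\,d\lambda\,dp\,dq,\qquad V(u)=\int_D\int_D|u(p)-u(q)|\,dp\,dq.$$
We call the triples counted by $N$ *alternating*. Note that
$$2\cdot\mathbf 1\{u(p)=u(q)\ne u(p_\lambda)\}=|u(p)-u(p_\lambda)|+|u(p_\lambda)-u(q)|-|u(p)-u(q)|.\tag{1}$$

**Proposition 1.** *For every measurable $u:D_{10}\to\{0,1\}$ there is $h\in\mathcal H$ with*
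$$\|u-h\|_{D_1}\lesssim N(u)+\sqrt{N(u)V(u)}.$$

*Proof.* **Step 1: qualitative stability.** We show that if $N(u_j)\to0$, then a subsequence converges in $L^1(D_{10})$ to an element of $\mathcal H$.

For $w:D_{10}\to[0,1]$ and $0<\lambda<1$, put
$$N_\lambda(w)=\iint\Big[w(p)w(q)(1-w(p_\lambda))+(1-w(p))(1-w(q))w(p_\lambda)\Big]dp\,dq.$$
For indicators, $N=\int_0^1N_\lambda\,d\lambda$. The cubic terms cancel, so the integrand equals
$$w(p_\lambda)+w(p)w(q)-w(p)w(p_\lambda)-w(q)w(p_\lambda).$$

Pass to a subsequence with $u_j\to w$ weak-$*$ in $L^\infty$. Then $u_j\otimes u_j\to w\otimes w$ weak-$*$. Any two of $p,q,p_\lambda$ can serve as linear coordinates, so $N_\lambda(u_j)\to N_\lambda(w)$. Dominated convergence gives $\int_0^1N_\lambda(w)\,d\lambda=0$. Approximating $w$ in $L^1$ by continuous functions shows that $N_\lambda(w)$ is continuous in $\lambda\in(0,1)$. It therefore vanishes for every such $\lambda$.

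Let $p,q\in D_{10}$ be density points of $A=\{w>0\}$, possibly equal. The convolution $\mathbf 1_{(1-\lambda)A}*\mathbf 1_{\lambda A}$ is continuous and positive at $p_\lambda$. Since $N_\lambda(w)=0$, we get $w=1$ almost everywhere near $p_\lambda$. Thus the density points of $A$ form an open convex set on which $w=1$ almost everywhere.

Similarly, the density points of $\{w<1\}$ form an open convex set on which $w=0$ almost everywhere. These two convex sets are disjoint and cover $D_{10}$ up to a null set. So either one is empty or a line separates them, and $w\in\mathcal H$ up to a null set. Finally, weak-$*$ convergence of indicators to an indicator implies $L^1$ convergence.

Now write $N=N(u)$. If $N$ exceeds a fixed positive constant, the proposition is trivial. We may therefore assume that $N$ is small and that
$$\|u-h_0\|_{D_{10}}\le1/100\quad\text{for some }h_0\in\mathcal H.$$

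**Step 2: away from the boundary line.** Suppose that $h_0$ is constant on a disc of radius $2a\ge1$ contained in $D_{10}$. Let $D'$ be the concentric disc of radius $a$. We claim that
$$\|u-h_0\|_{D'}\lesssim N.\tag{2}$$

Use the coordinates $p=y-\lambda v$, $q=y+(1-\lambda)v$, which have Jacobian $1$. Fix $\lambda\in[1/3,2/3]$ and $y\in D'$ with $u(y)\ne h_0(y)$. Among the $v$ with $|v|<a$, those for which $u(p)\ne h_0(p)$ or $u(q)\ne h_0(q)$ have measure at most $18/100$. All other such $v$ give alternating triples. Since $\pi a^2-18/100>1/2$, integration gives (2).

If $h_0$ is constant on $D_2$, then (2) finishes the proof. Otherwise its boundary line meets $D_2$, and so $V(u)\gtrsim1$. It remains to find $h$ with error $O(\sqrt N)$.

**Step 3: transversal lines.** For a line with direction $\theta$ and signed distance $s$ from $0$, let $A(\theta,s)$ be the three-dimensional measure of the alternating triples $t_1<t_2<t_3$ on its chord. In these coordinates,
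$$dp\,dq=|t_3-t_1|\,dt_1\,dt_3\,ds\,d\theta,\qquad d\lambda=\frac{dt_2}{|t_3-t_1|}.$$
Hence $N=2\int_0^\pi\int A(\theta,s)\,ds\,d\theta$. Choose $\theta$ within angle $1/10$ of the normal to the boundary of $h_0$, such that $\int A(\theta,s)\,ds\lesssim N$.

Use orthonormal coordinates $(s,t)$ with $t$ in this direction. After orienting $t$, on $[-4,4]\times[-8,8]\subset D_{10}$ we have $h_0=1$ for $t\le-3$ and $h_0=0$ for $t\ge3$.

Call $s\in[-3,3]$ *good* if
$$\big|\{t:4\le|t|\le7,\ u(s,t)\ne h_0(s,t)\}\big|\le1/2.$$
Apply (2) to finitely many discs of radius $1/2$ and use Markov's inequality. This shows that the bad $s$ have measure $O(N)$, which we may assume is at most $1/2$.

For good $s$, define
$$\gamma(s)=-6+\int_{-6}^6u(s,t)\,dt.$$
Then $|\gamma(s)|\le9/2$, and the following two measures are equal:
$$e(s):=\big|\{t\in[-6,\gamma(s)]:u(s,t)=0\}\big|=\big|\{t\in[\gamma(s),6]:u(s,t)=1\}\big|.$$
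A point of the first set, a point of the second, and a zero of $u(s,\cdot)$ in $[6,7]$ form an alternating triple. So $A(\theta,s)\ge e(s)^2/2$, and
$$\int_{\rm good}e(s)^2\,ds\lesssim N.\tag{3}$$

**Step 4: the function $\gamma$ is nearly affine.** Take good $s_1\in[-3,-2]$, $s_2\in[-1,1]$ and $s_3\in[2,3]$. Write $s_2=(1-\lambda)s_1+\lambda s_3$, so that $\lambda\in[1/5,4/5]$. Put $\gamma_i=\gamma(s_i)$, $e_i=e(s_i)$, and
$$\xi=\gamma_2-(1-\lambda)\gamma_1-\lambda\gamma_3.$$
For $(t_1,t_3)\in[-6,6]^2$, set $t_2=(1-\lambda)t_1+\lambda t_3$. Let $T$ be the measure of those $(t_1,t_3)$ for which the three points $(s_i,t_i)$ are alternating. Since $d\lambda\ge ds_2/6$,
$$\iiint T\,ds_1\,ds_2\,ds_3\le6N.\tag{4}$$

Let $\delta=|\xi|/9\le1$, and suppose first that $\xi>0$. On the square $(\gamma_1,\gamma_1+\delta)\times(\gamma_3,\gamma_3+\delta)$ we have $t_2<\gamma_2$. So the three values of $u$ are $0,1,0$, except on a subset of measure at most $\delta e_1+5\delta e_2+\delta e_3$. If $\xi<0$, use the square $(\gamma_1-\delta,\gamma_1)\times(\gamma_3-\delta,\gamma_3)$ and the pattern $1,0,1$. In both cases,
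$$\delta^2\le T+5\delta(e_1+e_2+e_3).$$
Hence $\xi^2\lesssim T+e_1^2+e_2^2+e_3^2$.

By (3) and (4), we can fix good $s_1,s_3$ with $\int_{\rm good}\xi^2\,ds_2\lesssim N$. Let $h$ be the indicator of the half-plane below the line through $(s_1,\gamma_1)$ and $(s_3,\gamma_3)$. Then Cauchy–Schwarz gives
$$\|u-h\|_{[-1,1]^2}\le O(N)+\int_{\rm good}\big(2e(s_2)+|\xi|\big)\,ds_2\lesssim\sqrt N.\qquad\square$$

**Lemma 2.** *Suppose that the boundary line of $h\in\mathcal H$ passes through the centre of a unit disc $D'\subset D_M$. Then every $h'\in\mathcal H$ satisfies*
$$\|h-h'\|_{D_M}\le8M^2\|h-h'\|_{D'}.$$

*Proof.* Parametrize each line through the centre by signed arclength $t$, with polar weight $|t|\,dt$. On almost every such line, the set $\{h\ne h'\}$ either is an interval with endpoint $0$, possibly empty, or contains a half-line with endpoint $0$. In both cases, its weight in $[-2M,2M]$ is at most $8M^2$ times its weight in $[-1,1]$. Integrate over directions. $\square$

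## 4. Proof of Theorem B

Assume that $[\mathfrak g,\mathfrak g]=\mathfrak e$ and $\mathfrak o\ne0$. Then $\Lambda$ has at least two elements. A nonzero ideal of a nilpotent algebra meets its centre, so we can fix $0\ne Z\in\mathfrak o$ central in $\mathfrak e$.

Choose a generic plane $P\subset\mathfrak h$, so that any two linearly independent weights remain independent on $P$. Put
$$U_\alpha=\{p\in P:\alpha(p)>2\}.$$
Give $P$ a Euclidean norm for which every $U_\alpha$ meets $D_1$.

The lines $\ker(\alpha|_P)$ are distinct for nonproportional weights. Hence there is $\theta_0>0$ such that any affine line in $P$ makes an angle less than $\theta_0$ with at most one of them. We can therefore fix $M\ge1$ with the following property.

> **(T)** For every affine line meeting $D_1$, there is $\ell\in\Lambda$ such that, for each $\alpha\in\Delta\setminus\ell$, the line passes through the centre of a unit disc contained in $D_M\cap U_\alpha$.

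### 4.1. A finite configuration

**Lemma 3.** *There are $m$ and $C_0$ such that, for every $\ell\in\Lambda$ and $t\ge1$, the element $\exp(tZ)$ is a product of $m$ elements $\exp X$. In each factor, $X\in\mathfrak g_\alpha$ for some $\alpha\in\Delta\setminus\ell$, and $\|X\|\le C_0t$.*

*Proof.* If $\beta\in\ell$ and $\alpha\notin\ell$, then $\alpha+\beta\notin\ell$. So the subalgebra generated by the $\mathfrak g_\alpha$ with $\alpha\notin\ell$ is already an ideal, and equals $\mathfrak i_\ell$. It is therefore a quotient of a free nilpotent algebra whose generators $Y_i$ map to vectors in these weight spaces.

In the corresponding free nilpotent group, Chow's theorem shows that products of a fixed number of elements $\exp(sY_i)$ with $|s|\le1$ cover a neighbourhood of $1$. Let $\tilde Z$ be a lift of $Z$. For a large fixed $C$, the dilation $Y_i\mapsto Y_i/(Ct)$ sends $\exp(t\tilde Z)$ into this neighbourhood. Dilate back and project to $G$. Adding trivial factors makes $m$ independent of $\ell$. $\square$

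Fix $r\ge2$ and put $z=\exp(e^rZ)$. Let
$$1=w_{\ell,0},\ w_{\ell,1},\ \dots,\ w_{\ell,m}=z$$
be the partial products from Lemma 3. Fix $\ell_0\in\Lambda$, put $g_i=w_{\ell_0,i}$, and set
$$W=\{g_iw_{\ell,j}:0\le i,j\le m,\ \ell\in\Lambda\}.$$
The size of $W$ is bounded independently of $r$. By (F1), its elements have length $O(r)$.

An *edge* is a triple $(g,g',\alpha)\in W\times W\times\Delta$ such that $g^{-1}g'=\exp X$ with $X\in\mathfrak g_\alpha$ and $\|X\|\le C_0e^r$. For a family of functions $u=(u_g)_{g\in W}$, put
$$\mathcal E(u)=\sum_{\text{edges }(g,g',\alpha)}\|u_g-u_{g'}\|_{D_M\cap U_\alpha}.$$
All constants below are independent of $r$.

**Lemma 4.** *If every $h_g$ belongs to $\mathcal H$, then $\|h_1-h_z\|_{D_1}\lesssim\mathcal E(h)$.*

*Proof.* Write $\mathcal E=\mathcal E(h)$ and $v_i=h_{g_iz}-h_{g_i}$.

Suppose that one of $h_{g_i},h_{g_iz}$ is nonconstant on $D_1$, and call it $h^0$. Apply (T) to its boundary line to obtain $\ell$. The points $g_iw_{\ell,j}$ form a path of $m$ edges between $g_i$ and $g_iz$, with all labels outside $\ell$. List the functions along this path as $h^0,\dots,h^m$, starting at the chosen end. By (T) and Lemma 2,
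$$\|h^0-h^j\|_{D_M}\le8M^2\big(\|h^0-h^{j-1}\|_{D_M}+\mathcal E\big).$$
Iterating gives $\|v_i\|_{D_1}\le C_1\mathcal E$. Hence, for every $i$,
$$\|v_i\|_{D_1}\le C_1\mathcal E,\qquad\text{or}\qquad v_i\equiv1\text{ on }D_1,\qquad\text{or}\qquad v_i\equiv-1\text{ on }D_1.\tag{5}$$

Let $\kappa=\min_\alpha|D_1\cap U_\alpha|>0$. If $(C_1+2)\mathcal E\ge\kappa$, the lemma is trivial. Assume the opposite inequality.

Suppose that $v_{i-1}\equiv1$ on $D_1$, and let $(g_{i-1},g_i,\alpha)$ be an edge. Since $z$ is central in $E$, the triple $(g_{i-1}z,g_iz,\alpha)$ is also an edge. Therefore
$$\int_{D_1\cap U_\alpha}v_i\ge\kappa-2\mathcal E>C_1\mathcal E,$$
and (5) forces $v_i\equiv1$ on $D_1$.

Thus $v_0\equiv1$ would imply $v_m\equiv1$. The first identity gives $h_z\equiv1$ on $D_1$. The second gives $h_z\equiv0$ there, because $g_m=z$. This is a contradiction. The case $v_0\equiv-1$ is symmetric. So the first alternative of (5) holds for $i=0$. $\square$

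Now take arbitrary measurable functions $u_g:D_{10M}\to\{0,1\}$. Approximate each on $D_M$ using Proposition 1, rescaled by $M$. Lemma 4 and the triangle inequality give
$$\|u_1-u_z\|_{D_1}\lesssim\mathcal E(u)+\sum_{g\in W}\Big(N(u_g)+\sqrt{N(u_g)V(u_g)}\Big).\tag{6}$$

### 4.2. Integration over cuts

By §2 we may assume that $F:G\to L^1(\mu)$ is $1$-Lipschitz, since a bounded change in $F$ affects $(*)$ only through its constant. The image of $F$ is then separable, so we may take $\mu$ to be $\sigma$-finite.

Let $r_0$ be a large constant. Take $n$ large, $r_0\le r\le\sqrt n$, and $x\in B(n/2)$. For $g\in W$ and $p\in D_{10M}$, put
$$F_g(p)=F\big(xg\exp(rp)\big).$$
All the points $xg\exp(rp)$ lie in $B(n)$. Choose jointly measurable representatives and define
$$u_g(p)=\mathbf 1\{F_g(p)(\omega)>\tau\}.$$
Let $\nu$ be the product of $\mu$ and Lebesgue measure in $\tau$. For $p,q$ outside a null set,
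$$\int|u_g(p)-u_{g'}(q)|\,d\nu=\|F_g(p)-F_{g'}(q)\|.$$
We integrate each term of (6) against $\nu$.

*The left side.* By (F1), $|z|\ge3cr$ for a constant $c>0$. For $p$ in a fixed small disc, $|\exp(rp)|\le cr$, and so $d(\exp(rp),z\exp(rp))\ge cr$. The integral of the left side is therefore $\gtrsim\rho_{F,n}(cr)$.

*The edges.* Let $g'=g\exp X$ give an edge with label $\alpha$, and let $p\in D_M\cap U_\alpha$. Then
$$d\big(g\exp(rp),g'\exp(rp)\big)=\big|\exp(e^{-r\,\mathrm{ad}\,p}X)\big|\lesssim r^{\dim G}e^{-2r}e^r\lesssim1.$$
Hence $\int\mathcal E(u)\,d\nu\lesssim1$.

*The remaining terms.* Each $F_g$ has image of diameter $O(r)$, so $\int V(u_g)\,d\nu\lesssim r$. Put $N_g(x)=\int N(u_g)\,d\nu$. By (1),
$$2N_g(x)=\iiint\Big(\|F_g(p)-F_g(p_\lambda)\|+\|F_g(p_\lambda)-F_g(q)\|-\|F_g(p)-F_g(q)\|\Big)d\lambda\,dp\,dq.\tag{7}$$
In particular, $N_g(x)\lesssim r$.

Cauchy–Schwarz now gives $\rho_{F,n}(cr)\lesssim1+\sum_g\sqrt{rN_g(x)}$. Therefore
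$$\rho_{F,n}(cr)^2\lesssim1+r\sum_{g\in W}N_g(x).\tag{8}$$

### 4.3. Summation over scales

Define
$$\psi(w)=\int\|F(xw)-F(x)\|\,dm_{n/2}(x).$$
Then $0\le\psi(w)\le|w|$ and $|\psi(ww')-\psi(w)|\le|w'|$. If $|a|,|b|\lesssim r\le\sqrt n$, then (F3) gives
$$\int\|F(xa)-F(xb)\|\,dm_{n/2}(x)=\psi(a^{-1}b)+O(1).$$

The algebra $\mathfrak h$ is nilpotent, and $[\mathfrak h,\mathfrak h]\subset\mathfrak e$ because $Q$ is abelian. For $p,q\in D_{10M}$, the Baker–Campbell–Hausdorff formula gives
$$\exp(-rp)\exp(rq)=\exp(r(q-p))\exp Y,$$
where $Y\in\mathfrak e$ has norm polynomially bounded in $r$. By (F1), $|\exp Y|\lesssim\log r$.

Consequently, the average of (7) over $x$ equals $\mathcal D(r)+O(\log r)$, where, with $v=q-p$,
$$\mathcal D(r)=\iiint\Big[\psi(\exp(\lambda rv))+\psi(\exp((1-\lambda)rv))-\psi(\exp(rv))\Big]d\lambda\,dp\,dq.$$
Averaging (8) yields
$$\rho_{F,n}(cr)^2\lesssim r\big(\mathcal D(r)+C\log r\big).\tag{9}$$

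For fixed $v$, the function $\phi(r)=\psi(\exp(rv))/r$ is nonnegative and uniformly bounded. So for $0<a<b$ and $0<\lambda<1$,
$$\int_a^b\big(\phi(\lambda r)-\phi(r)\big)\frac{dr}r=\int_{\lambda a}^a\phi\,\frac{dr}r-\int_{\lambda b}^b\phi\,\frac{dr}r\le C\log\frac1\lambda.$$
The integrand defining $\mathcal D(r)$, divided by $r$, is
$$\lambda\big(\phi(\lambda r)-\phi(r)\big)+(1-\lambda)\big(\phi((1-\lambda)r)-\phi(r)\big).$$
Since $\lambda\log(1/\lambda)$ is bounded, $\int_a^b\mathcal D(r)\,r^{-2}dr$ is bounded above independently of $a$, $b$ and $n$.

Divide (9) by $r^3$ and integrate over $[r_0,\sqrt n]$. After adjusting the limits as in §2, we obtain $(*)$.

Since $\rho_F\le\rho_{F,n}$, letting $n\to\infty$ shows that every $L^1$-attainable function satisfies $(C_2)$. The converse is Tessera's theorem, recalled in §1.1. This proves Theorem B. $\square$

## 5. The embedding

### 5.1. Extensions of a nilpotent group by a line

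Let $H=K\rtimes\{a_s\}_{s\in\mathbb R}$, with $K$ simply connected nilpotent. Put
$$\Theta(ka_s)=|s|+\log(1+|k|_K).$$
Conjugation by $a_s$ is $e^{C|s|}$-Lipschitz on $K$. It follows that
$$\Theta(gg')\lesssim\Theta(g)+\Theta(g'),\qquad\Theta(g)\lesssim1+|g|.\tag{10}$$
For the second estimate, note that a product of $j$ elements of $B(1)$ has $K$-component of length at most $Cje^{Cj}$.

**Proposition 5.** *There is $\Psi:H\to L^1$ with $L(\Psi)<\infty$ and*
$$\Theta(g^{-1}g')\lesssim1+\|\Psi(g)-\Psi(g')\|.$$

*Proof.* For $n\in\mathbb Z$, define a metric on $K$ by
$$\delta_n(k,k')=|a_{-n}k^{-1}k'a_n|_K.$$
The spaces $(K,\delta_n)$ are all isometric. Fix $b\ge2$ such that $b^{-1}\delta_n\le\delta_{n+1}\le b\delta_n$ for all $n$.

**Random colourings.** For each $s\in\mathbb Z$ and $R\ge1$ there is a random function $\sigma:K\to\{0,1\}$ such that
$$\mathbb P(\sigma(k)\ne\sigma(k'))\lesssim\frac{\delta_s(k,k')}R,\qquad \mathbb P(\sigma(k)\ne\sigma(k'))\ge\frac13\ \text{ if }\delta_s(k,k')\ge2R.\tag{11}$$

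It suffices to construct $\sigma$ for $s=0$. Put
$$T_k=\{(y,t)\in K\times(0,R):\delta_0(y,k)<t\}.$$
These sets have a common measure $v$, and $v\gtrsim R\operatorname{vol}B_K(R)$ by doubling. Also
$$|T_k\triangle T_{k'}|\le2\delta_0(k,k')\operatorname{vol}B_K(R),$$
and the two sets are disjoint when $\delta_0(k,k')\ge2R$. Take a Poisson process of intensity $1/v$, and let $\sigma(k)$ be the parity of its number of points in $T_k$. The probability in (11) equals $\frac12\big(1-e^{-2|T_k\triangle T_{k'}|/v}\big)$, which gives both bounds.

For every integer interval $I=[s,s+2^j)$ with $j\ge1$, choose such a colouring $\sigma_I$ for the metric $\delta_s$ and the radius $R=b^{2\cdot2^j}$.

**Random permutations.** Fix $J\ge2$. Let $\tau$ be uniform in $\{0,\dots,2^J-1\}$ and independent of the colourings. For $0\le j\le J$, a *block of level $j$* is an integer interval $\tau+2^jq+[0,2^j)$ with $q\in\mathbb Z$. Let $I_j(n)$ be the block of level $j$ containing $n$.

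For $k\in K$, define $\Phi_k:\mathbb Z\to\mathbb Z$ as follows. To obtain $\Phi_k(n)-\tau$ from $n-\tau$, flip the binary digit of weight $2^{j-1}$ for each $1\le j\le J$ with $\sigma_{I_j(n)}(k)=1$.

This is a permutation. It preserves each block of level $J$ and maps blocks onto blocks of the same level. The image of a block, as a set, depends only on the values $\sigma_I(k)$ for the blocks $I$ strictly containing it. Put
$$S(k,n)=\Phi_k\big(\{i\in\mathbb Z:i<n\}\big),\qquad\Psi_J(k,n)=\mathbf 1_{S(k,n)}-\mathbf 1_{S(1,0)}.$$
We regard $\Psi_J(k,n)$ as an element of $L^1(\Omega\times\mathbb Z)$, where $\Omega$ is the probability space. Its sum over $\mathbb Z$ is always $n$. Thus
$$\|\Psi_J(k,n)-\Psi_J(k',n')\|\ge|n-n'|,\quad\text{with equality if }k=k'.\tag{12}$$

**Upper bound.** If $\sigma_{I_j(n)}(k)=\sigma_{I_j(n)}(k')$ for all $1\le j\le J$, then $S(k,n)=S(k',n)$. Otherwise, let $j$ be the largest level at which they differ.

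The set $\{i<n\}\setminus I_j(n)$ is a union of blocks of level $J$ and of halves of the blocks $I_{j'}(n)$ with $j'>j$. Each of these has the same image under $\Phi_k$ and $\Phi_{k'}$, and so does $I_j(n)$. Hence $|S(k,n)\triangle S(k',n)|\le2^j$. By (11),
$$\|\Psi_J(k,n)-\Psi_J(k',n)\|\lesssim\sum_{j\ge1}2^j\,\frac{b^{2^j}\delta_n(k,k')}{b^{2\cdot2^j}}\lesssim\delta_n(k,k').\tag{13}$$

**Lower bound.** Suppose that $2\le j\le J$ and $\delta_n(k,k')\ge2b^{3\cdot2^j}$. Conditionally on $\tau$, the colouring $\sigma_{I_j(n)}$ separates $k$ from $k'$ with probability at least $1/3$.

On this event, the block $I'=I_{j-1}(n)$ has different images under $\Phi_k$ and $\Phi_{k'}$. So $\Phi_k(I')=\Phi_{k'}(I'')$ for a block $I''$ not containing $n$. The set $S(k',n)$ therefore contains either all or none of $\Phi_k(I')$. On the other hand, $S(k,n)$ contains exactly $n-\min I'$ of its points.

The number $n-\min I'$ is uniform in $\{0,\dots,2^{j-1}-1\}$. Its mean distance to $\{0,2^{j-1}\}$ is $2^{j-3}$. Hence
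$$\|\Psi_J(k,n)-\Psi_J(k',n)\|\ge2^j/24.\tag{14}$$

**Conclusion.** By (12) and (13), the sequence $(\Psi_J(k,n))_J$ is bounded. Let $\Psi(k,n)$ be its class in an ultraproduct, which is an $L^1$-space by (F5). The estimates (12)–(14) persist, with (14) now valid for all $j\ge2$. Therefore
$$\log(1+\delta_n(k,k'))\lesssim1+\|\Psi(k,n)-\Psi(k',n)\|\le1+2\|\Psi(k,n)-\Psi(k',n')\|.$$

Set $\Psi(ka_s)=\Psi(k,\lfloor s\rfloor)$. By (12) and (13), points at distance at most $1$ have images at bounded distance, so $L(\Psi)<\infty$. Finally,
$$\Theta\big((ka_n)^{-1}k'a_{n'}\big)=|n-n'|+\log(1+\delta_n(k,k')).$$
This proves the required lower bound at integer heights, and (10) extends it to real heights. $\square$

### 5.2. Groups with $\mathfrak o=0$

Let $G$ be triangulable with $\mathfrak o=0$. If $\Delta=\emptyset$, then $G=Q$ and there is nothing to prove.

Fix $\ell\in\Lambda$. The diagonal entries of the triangularized adjoint representation are characters of $\mathfrak g$. They are determined by their restrictions to $\mathfrak h$, which are the weights. So a weight spanning $\ell$ extends to a character $\chi$, and all diagonal entries on $\mathfrak g/\mathfrak i_\ell$ are multiples of $\chi$.

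By Engel's theorem, the kernel of $\chi$ in $\mathfrak g/\mathfrak i_\ell$ is nilpotent. Hence
$$G/\exp\mathfrak i_\ell=K_\ell\rtimes\mathbb R,$$
with $K_\ell$ simply connected nilpotent and containing the image of $E$. Let $\Psi_\ell$ and $\Theta_\ell$ be the pullbacks to $G$ of the maps of §5.1, and let $\pi:G\to Q$ be the projection.

We claim that $(\pi,(\Psi_\ell)_{\ell\in\Lambda})$ is a quasi-isometric embedding into $Q\times L^1$. The upper bound is clear. For the lower bound, let $w=g^{-1}g'$ and
$$T=1+|\pi(w)|_Q+\sum_\ell\|\Psi_\ell(g)-\Psi_\ell(g')\|.$$
Choose a lift $v\in G$ of $\pi(w)$ with $|v|\lesssim T$, and write $v^{-1}w=\exp X$ with $X\in\mathfrak e$. Proposition 5 and (10) give $\Theta_\ell(\exp X)\lesssim T$. By (F2),
$$\log\big(2+\|X\bmod\mathfrak i_\ell\|\big)\lesssim T\quad\text{for every }\ell.$$
Since $\mathfrak o=0$, the linear map $\mathfrak e\to\bigoplus_\ell\mathfrak g/\mathfrak i_\ell$ is injective. Hence $\log(2+\|X\|)\lesssim T$. By (F1), $|w|\le|v|+|\exp X|\lesssim T$, which proves the claim.

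## 6. Completion of the proofs

### 6.1. Proof of Theorem A

If $\mathfrak o=0$, then §5.2 embeds $G$ quasi-isometrically into $Q\times L^1$. If $Q$ is also abelian, this gives a quasi-isometric embedding into $L^1$.

Conversely, suppose that $G$ embeds quasi-isometrically into $L^1$. By (F4) and (F5), the Carnot group associated with $Q$ embeds bi-Lipschitzly into $L^1$. By [EGLNN, Theorem 1.2], such a Carnot group is abelian. So $Q$ is abelian. Since $f(t)=t$ fails $(C_2)$, Theorem B gives $\mathfrak o=0$. $\square$

### 6.2. Proof of Corollary C

**The group and its symmetric space.** Both are quasi-isometric to the Iwasawa subgroup $G=AN$. This group is triangulable, with $\mathfrak h=\mathfrak a$, $\mathfrak e=\mathfrak n$ and $Q=A$. Its nonzero weights are the positive restricted roots.

A simple factor of rank at least two has simple roots $\alpha,\beta$ with $\langle\alpha,\beta\rangle<0$. The representation theory of an $\mathfrak{sl}_2$-triple for $\alpha$ gives $[\mathfrak g_\alpha,\mathfrak g_\beta]\ne0$. Every line $\ell$ misses $\alpha$ or $\beta$, so this bracket lies in every ideal $\mathfrak i_\ell$. Thus $\mathfrak o\ne0$, and Theorem B gives $(*)$.

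**Lattices.** Let $\Gamma<S$ be an irreducible lattice. We use induction as in Shalom [Sh], together with two known facts. The inclusion $\Gamma\to S$ is a quasi-isometric embedding [LMR]. In $\Gamma\backslash S$, the set of points at distance more than $t$ from the base point has exponentially small measure [KM, §5].

By the second fact, there is a Borel fundamental domain $\Omega$ for $\Gamma\backslash S$, with normalized Haar measure, such that $\int_\Omega|x|\,dx<\infty$. For $x\in\Omega$ and $g\in S$, write
$$xg=\gamma(x,g)\,(x\cdot g),\qquad\gamma(x,g)\in\Gamma,\quad x\cdot g\in\Omega.$$
The maps $x\mapsto x\cdot g$ preserve the measure. Since $\gamma(x,g)^{-1}\gamma(x,h)=(x\cdot g)\,g^{-1}h\,(x\cdot h)^{-1}$,
$$\big|d_S(\gamma(x,g),\gamma(x,h))-d_S(g,h)\big|\le|x\cdot g|+|x\cdot h|.\tag{15}$$

Given $F:\Gamma\to L^1$ with $L(F)<\infty$, define $\tilde F:S\to L^1(\Omega;L^1)$ by $\tilde F(g)(x)=F(\gamma(x,g))$. Integrating (15) and using [LMR] gives $L(\tilde F)\lesssim L(F)$.

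Choose $R$ such that $\{x\in\Omega:|x|>R\}$ has measure at most $1/6$. For any $g,h$, the three lengths $|x|$, $|x\cdot g|$ and $|x\cdot h|$ are at most $R$ on a set of measure at least $1/2$. Hence, for a constant $C$ and large $t$,
$$\rho_{\tilde F,n}(t)\ge\tfrac12\rho_{F,Cn}(t/C).$$
So $(*)$ passes from $S$ to $\Gamma$. With Tessera's sufficient condition, this proves part 1.

**Distortion of balls.** Suppose that a map $F:B(2n)\to L^1$ on a ball of $\Gamma$ satisfies $F(1)=0$ and
$$d(g,h)/D\le\|F(g)-F(h)\|\le d(g,h).$$
Multiply $F(g)$ by $\min\{1,(2-|g|/n)_+\}$ and extend by zero. The resulting map is $3$-Lipschitz and agrees with $F$ on $B(n)$. So $(*)$ gives $D^2\gtrsim\log n$.

The matching upper bound follows from Tessera's linear $L^2$-isoperimetric profile inside balls [T, §1.2]. It provides functions $\varphi_j\in L^2(G)$ supported in $B(2^j)$, with
$$\|\varphi_j\|_2=2^j,\qquad\|\varphi_j(g^{-1}\cdot)-\varphi_j\|_2\lesssim1+|g|.$$
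The Hilbert direct sum of the maps $g\mapsto\varphi_j(g^{-1}\cdot)$, over $1\le2^j\le Cn$, has $L\lesssim\sqrt{\log n}$. By disjointness of supports, it separates points at distance $t\in[3,Cn]$ by $\gtrsim t$. Pull it back to $\Gamma$ by a quasi-isometry, add the coordinate $g\mapsto\delta_g\in\ell^2(\Gamma)$, and embed the resulting Hilbert space into $L^1$. This proves part 2. $\square$

### 6.3. Equivariant embeddings

We include the standard averaging argument, which goes back to Gromov; see also [NP].

Let $G$ be triangulable or polycyclic, and let $F:G\to L^1$ be Lipschitz. Since $G$ is solvable, there is a right-invariant mean $\mathfrak m$ on its bounded functions. Consider the vector lattice of bounded maps $\xi:G\to L^1$ such that $\sup_x\|\xi(xs)-\xi(x)\|\to0$ as $s\to1$. Give it the seminorm $\mathfrak m(x\mapsto\|\xi(x)\|)$.

By (F5), its Hausdorff completion is an $L^1$-space. Right translation defines a continuous isometric representation of $G$ on it. The formula
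$$b(g)(x)=F(xg)-F(x)$$
defines a continuous cocycle, and
$$\rho_F(|g|)\le\|b(g)\|\le\operatorname{Lip}(F)\,|g|.$$
Thus every $L^1$-attainable function is attained by a cocycle. In particular, when $Q$ is abelian and $\mathfrak o=0$, there is an affine isometric action on an $L^1$-space with linear compression.

## References

[BDS] S. Buyalo, A. Dranishnikov, V. Schroeder, *Embedding of hyperbolic groups into products of binary trees*, Invent. Math. 169 (2007).

[C] Y. de Cornulier, *Dimension of asymptotic cones of Lie groups*, J. Topology 1 (2008); arXiv:math/0703192.

[CK1] J. Cheeger, B. Kleiner, *Differentiating maps into $L^1$, and the geometry of BV functions*, Ann. of Math. 171 (2010).

[CK2] J. Cheeger, B. Kleiner, *Metric differentiation, monotonicity and maps to $L^1$*, Invent. Math. 182 (2010).

[CK3] J. Cheeger, B. Kleiner, *Realization of metric spaces as inverse limits, and bilipschitz embedding in $L_1$*, Geom. Funct. Anal. 23 (2013).

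[CKN] J. Cheeger, B. Kleiner, A. Naor, *Compression bounds for Lipschitz maps from the Heisenberg group to $L_1$*, Acta Math. 207 (2011).

[EGLNN] S. Eriksson-Bique, C. Gartland, E. Le Donne, L. Naples, S. Nicolussi-Golo, *Nilpotent groups and biLipschitz embeddings into $L^1$*, arXiv:2112.11402.

[G] Y. Guivarc'h, *Croissance polynomiale et périodes des fonctions harmoniques*, Bull. Soc. Math. France 101 (1973).

[GVZ] C. Gartland, I. Vergara, T. Zheng, *$L_1$ actions and embeddings of Property A spaces*, arXiv:2606.17346.

[KM] D. Kleinbock, G. Margulis, *Logarithm laws for flows on homogeneous spaces*, Invent. Math. 138 (1999).

[LMR] A. Lubotzky, S. Mozes, M. S. Raghunathan, *The word and Riemannian metrics on lattices of semisimple groups*, Publ. Math. IHÉS 91 (2000).

[LN] V. Lafforgue, A. Naor, *Vertical versus horizontal Poincaré inequalities on the Heisenberg group*, Israel J. Math. 203 (2014).

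[LR] J. R. Lee, P. Raghavendra, *Coarse differentiation and multi-flows in planar graphs*, arXiv:0804.1573.

[LS] J. R. Lee, A. Sidiropoulos, *Near-optimal distortion bounds for embedding doubling spaces into $L_1$*, STOC 2011.

[NP] A. Naor, Y. Peres, *$L_p$ compression, traveling salesmen, and stable walks*, Duke Math. J. 157 (2011).

[NY1] A. Naor, R. Young, *Vertical perimeter versus horizontal perimeter*, Ann. of Math. 188 (2018).

[NY2] A. Naor, R. Young, *Foliated corona decompositions*, Acta Math. 229 (2022).

[O] D. Osin, *Exponential radicals of solvable Lie groups*, J. Algebra 248 (2002).

[P] S. Pauls, *The large scale geometry of nilpotent Lie groups*, Comm. Anal. Geom. 9 (2001).

[R] S.-Y. Ryoo, *Quantitative nonembeddability of groups of polynomial growth into uniformly convex spaces*, arXiv preprint (2022).

[Sh] Y. Shalom, *Rigidity of commensurators and irreducible lattices*, Invent. Math. 141 (2000).

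[T] R. Tessera, *Asymptotic isoperimetry on groups and uniform embeddings into Banach spaces*, Comment. Math. Helv. 86 (2011).
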